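\documentclass[reqno, 11pt, a4paper, oneside]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{notation}[teo]{Notation}

\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\bP{\mathbf{P}}
\def\pr{\operatorname{pr}}
\def\Re{\operatorname{Re}}
\newcommand{\ns}[1]{\| #1 \|_{\mathrm{s}}}
\newcommand{\nU}[1]{\| #1 \|_{\mathrm{u}}}

\title{Lifting phases through all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of the Fourier uniformity conjecture, valid for intervals of any length $H$ and with a saving of a power of $\log H$.
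\end{abstract}

\maketitle

\section{Introduction}

Our goal is the following inverse theorem.

\begin{teo}
\label{main}
There is an absolute constant $C>0$ with the following property. Let $0<\eta \le 1/2$, let $\exp(\eta^{-C}) \le H \le X$ and let $g$ be a complex-valued multiplicative function with $|g| \le 1$ and
\begin{equation}
\label{A}
\int_X^{2X} \sup_{\alpha} \left| \sum_{x \le n \le x+H} g(n) e(\alpha n) \right| dx \ge \eta H X.
\end{equation}
Then there are a primitive Dirichlet character $\chi$ of conductor at most $\eta^{-C}$ and a real number $t$ with $|t| \le \eta^{-C} X^2/H^2$ such that
\begin{equation}
\label{pret}
\sum_{p \le X} \frac{1-\Re ( g(p) \overline{\chi}(p) p^{-it} )}{p} \le C \log (1/\eta).
\end{equation}
\end{teo}

The sum in (\ref{pret}) is the square of the pretentious distance \cite{GS2} between $g$ and $\chi(n)n^{it}$. Write $\mathbb{D}(g;T,Q)$ for the least such distance, measured on the primes up to $T$, among all $|t| \le T$ and all characters of modulus at most $Q$. For $H \le X^{1/2}$ the theorem then gives $\mathbb{D}(g;\eta^{-C}X^2/H^2,\eta^{-C})^2 \lesssim \log(1/\eta)$. For the Liouville and M\"obius functions, the sum in (\ref{pret}) is at least $\frac14 \log\log X-O(1)$ whenever $|t| \le X^3$ and the conductor is at most $(\log X)^{1/125}$ (apply \cite[(1.12)]{MRT0} with $X^3$ in place of $X$). Choosing $\eta$ to be a small negative power of $\log H$ we get the following consequence.

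\begin{coro}
There is an absolute constant $c>0$ such that, if $g$ is the Liouville or the M\"obius function and $2 \le H \le X$, then
$$ \int_X^{2X} \sup_{\alpha} \left| \sum_{x \le n \le x+H} g(n) e(\alpha n) \right| dx \lesssim \frac{HX}{(\log H)^c}.$$
\end{coro}

The Fourier uniformity conjecture asks for the bound $o(HX)$ whenever $H \to \infty$. It was obtained for $H \ge X^{\varepsilon}$ in \cite{MRT} (see also \cite{W1}) and for $H \ge \exp((\log X)^{5/8+\varepsilon})$ in \cite{MRTTZ}. Walsh \cite{W2} reached $H \ge \exp(C(\log X \log\log X)^{1/2})$, with $\eta$ fixed and $|t| \le CX^2/H^{2-\rho}$ for any fixed $\rho>0$. Under GRH he later reached $H \ge (\log X)^{K}$, with $K$ depending on $\eta$ \cite{W3}. The closest unconditional result is due to Pilatte \cite{P}. He proves (\ref{pret}), with $|t| \le X^2/H^{2-o(1)}$, for $H = \exp((\log X)^{2/5+\varepsilon})$ and $\eta \ge C(\log\log X)^{-1/2}$, and notes that this rate is the limit of arguments based on Elliott's inequality.

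Theorem \ref{main} imposes no lower bound on $H$ in terms of $X$, and it allows $\eta$ to be a negative power of $\log H$. Decay of this type was known with the supremum outside the integral, where Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT0} save $\frac{\log\log H}{\log H}+(\log X)^{-1/700}$ for the Liouville function. We need no information on zeros of $L$-functions beyond the Vinogradov--Korobov region and the Landau--Page theorem. In particular, the zero-free half-plane announced in \cite{O} is not used.

The functions $n^{it}$, the Dirichlet characters and the indicator function of the integers without small prime factors show that the three bounds in the conclusion can only be improved in the value of $C$. Since (\ref{pret}) is trivial for $\eta \le 1/\log X$, the theorem holds for every $\eta$ when $H \ge \exp((\log X)^{\varepsilon})$, with $C$ depending on $\varepsilon$. For shorter intervals one would like the hypothesis $H \ge \eta^{-C}$ to suffice. We have not been able to prove this. Our argument discards the integers with no prime factor below $H$, so it cannot save more than $1/\log H$.

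Previous proofs fix one range of primes below $H$ and use it to connect distant intervals. We instead pass through a sequence of ranges, as Matom\"aki and Radziwi\l\l\ do in \cite{MR}. By (\ref{A}), $g$ correlates with a function that is a linear phase on each short interval. At each step we replace this test function by an average of dilates $m \mapsto \Psi(dm)$, where $\Psi$ is a combination of linear phases on much longer intervals. The losses in the correlation and in the $L^2$ norm are summable over the steps.

In Section \ref{lifts} we construct the lifts that produce $\Psi$. Lifting frequencies to larger scales is an idea of Walsh \cite{W1,W2}, and the rigidity behind Lemma \ref{rigid} is of the kind exploited in \cite{W3,P}. We obtain the lifts from the Hahn--Banach theorem, in the manner of \cite{Go}, and this lets us treat them as nearly linear operators. Section \ref{setting} fixes the ranges of primes and shows that the associated divisor weights are pseudorandom, in the spirit of \cite{GT}.

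The main step is in Section \ref{change}. As in \cite{BSZ,K,MRT0}, factoring out primes and applying Cauchy--Schwarz leaves the mean square of the test function, averaged along multiples of those primes. The difficulty is that our primes soon become much larger than $H$, so that the multiples of each one miss almost every interval. We deal with this by applying Bonferroni's inequality to the Efron--Stein decomposition \cite{ES} of $\Psi(dm)$, seen as a function of the prime factors of $d$. The resulting majorant can be evaluated on the long intervals, and a polynomial cutoff makes it essentially sharp.

Eventually $d$ exceeds a large power of $X$, and in Section \ref{last} classical estimates reduce matters to a bounded number of characters. Section \ref{character} completes the proof by comparing $g$ with a function that agrees with a character on the large primes. This splitting goes back to Granville and Soundararajan \cite{GS}, and the correlations of the model are computed as in \cite{Kl}.

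\begin{notation}
The relations $U \lesssim V$ and $U=O(V)$ mean that $|U|/V$ is bounded by an absolute constant, and $U \sim V$ means $U \lesssim V \lesssim U$. The letter $c$ stands for a small positive absolute constant that may vary. We put $e(x)=e^{2\pi i x}$ and write $\|x\|$ for the distance from $x$ to $\Z$. From now on we fix $H \le X$, with $H$ larger than any given absolute constant, and a multiplicative function $g$ with $|g| \le 1$. We set $\tau=\min(H,X^{1/2})/X$.
\end{notation}

\section{Lifts}
\label{lifts}

This section introduces our test functions and the operators acting on them. For functions on $\N$, one of which has finite support, we put
$$\langle F,F' \rangle = \sum_n \frac{F(n)\overline{F'(n)}}{n}, \qquad \|F\|_2^2=\langle F,F \rangle.$$
The dilation $\delta_d F(m)=F(dm)$ has adjoint $\delta_d^* F(n)=d 1_{d|n}F(n/d)$, and $\delta_p$ commutes with $\delta_q^*$ for distinct primes $p,q$. We say $F$ has \emph{height} $Z$ if it is supported on $n \sim Z$.

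\begin{defi}
A \emph{cell} is an interval $[(1+\tau)^i,(1+\tau)^{i+1})$. A function is \emph{basic} if on each cell it has the form $z 1_I(n)e(\alpha n)$, where $|z| \le 1$, $\alpha \in \R$ and the interval $I$ may depend on the cell. The \emph{sparse norm} $\ns{F}$ is the least $A$ such that $F$ is $A$ times an average of basic functions. The \emph{uniformity norm} $\nU{F}$ is the supremum of $|\langle F,\Phi \rangle|$ over all basic $\Phi$.
\end{defi}

These norms are dual to each other on the functions supported on any finite union of cells. A dilate of a cell meets at most two cells, so
$$\|F\|_\infty \le \ns{F}, \quad \ns{FF'} \le \ns{F}\ns{F'}, \quad \ns{\delta_d F} \le 2\ns{F}, \quad \nU{\delta_d^*F} \le 2\nU{F}.$$
For $F$ of height $Z$ and $1 \le L \le Z$ we also put
$$\|F\|_{[L]}=\frac{1}{Z}\sum_{i} \ \sup_{I \subseteq (iL,(i+1)L]} \ \sup_\alpha \left| \sum_{n \in I} F(n)e(\alpha n) \right|,$$
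where $I$ runs over intervals. Then $\|F\|_{[L]} \lesssim \|F\|_{[L']}$ if $L' \le L$, and $\nU{F} \sim \|F\|_{[\tau Z]}$ by partial summation.

A \emph{bin} is the set of primes in a subinterval of $[P,2P]$ that starts at $P$, and we denote it by $P$ as well. The average $\E_{p \in P}$ gives $p$ a weight proportional to $1/p$. We define
$$D_P=\E_{p \in P} \, \overline{g(p)} \delta_p.$$
For the rest of this section $R$ is large and $\varepsilon>0$. We only consider bins whose primes are at most $R$ and have weight at most $\varepsilon^2$. In particular $\varepsilon \ge 1/R$.

The next lemma says that restricting to the multiples of a typical prime does not create new large Fourier coefficients.

\begin{lema}
\label{rigid}
Let $F=\E_i \, \delta_{q_i}^*\Psi_i$ be a finite average of functions of height $Z$, where $\tau Z \ge R^8$, each $q_i$ is $1$ or a prime up to $R$, and $\ns{\Psi_i} \le A$. Put $F^{(p)}=\E_i 1_{q_i \neq p} \, \delta_{q_i}^*\Psi_i$. Then, for every bin $P$,
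$$\E_{p \in P} \nU{\delta_p F^{(p)}} \lesssim \nU{F}+\varepsilon A.$$
\end{lema}

\begin{proof}
Fix a cell. After refining the average, we may write $F=2A \, \E_i F_i$ on this cell, with
$$F_i(n)=z_i 1_{I_i}(n) \sum_{b \bmod q_i} e((\beta_i+b/q_i)n), \qquad |z_i| \le 1.$$
For a subinterval $I$ of the cell, put $\widehat{F}(I,\alpha)=(\tau Z)^{-1}\sum_{n \in I}F(n)e(-\alpha n)$. There are $O(1/\tau)$ cells to consider, so on expanding $p1_{p|n}$ into additive characters it suffices to prove
\begin{equation}
\label{cell}
\E_{p \in P} \sup_{I,\beta} \left| \sum_{k \bmod p} \widehat{F^{(p)}}(I,\beta+k/p) \right| \le \sup_{I,\alpha}|\widehat{F}(I,\alpha)|+O(\varepsilon A).
\end{equation}

Given $p$, $I$ and $\beta$, say that $i$ \emph{resonates} with $k$ if $q_i \neq p$ and $\|\beta_i+b/q_i-\beta-k/p\| \le R^{-5}$ for some $b$. Each $i$ resonates with at most one $k$. We always have $\widehat{F_i}=O(1)$, while $|\widehat{F_i}(I,\beta+k/p)| \le R^{-2}$ if $q_i \neq p$ and $i$ does not resonate with $k$. Let $w_k$ be the probability that $i$ resonates with $k$, and let $k_0$ maximise it. The sum in (\ref{cell}) equals
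$$\widehat{F}(I,\beta+k_0/p)+O\Big(A \sum_{k \neq k_0}w_k+A \, \P(q_i=p)+A/R\Big).$$

Let $E_p$ be the event that two independent indices $i,i'$ satisfy $p \nmid q_iq_{i'}$ and that $\beta_i-\beta_{i'}$ is within $2R^{-5}$ of a fraction whose reduced denominator is a multiple of $p$ and divides $pq_iq_{i'}$. This event does not depend on $I$ or $\beta$, and
$$\Big(\sum_{k \neq k_0}w_k\Big)^2 \le \sum_{k \neq k'}w_kw_{k'} \le \P(E_p).$$
For fixed $i,i'$, the fractions belonging to two different primes $p$ are distinct and hence at least $R^{-4}$ apart. So $E_p$ holds for at most one $p$, and $\E_{p \in P}\P(E_p) \le \varepsilon^2$. Since also $\E_{p \in P}\P(q_i=p) \le \varepsilon^2$, we obtain (\ref{cell}).
\end{proof}

The function $D_P^*\Psi$ is supported on multiples of the primes in $P$, and its sparse norm is large. By duality, however, it can be replaced by a function of small sparse norm.

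\begin{lema}
\label{lift}
Let $\Psi$ have height $Z$, with $\tau Z \ge R^8$, and let $P$ be a bin. There is a function $U_P\Psi$, supported on the cells that meet the support of $D_P^*\Psi$, such that
$$\ns{U_P\Psi} \lesssim \ns{\Psi}, \qquad \nU{U_P\Psi-D_P^*\Psi} \lesssim \varepsilon \ns{\Psi}.$$
\end{lema}

\begin{proof}
Assume $\ns{\Psi}=1$. For every $F$ supported on these cells, Lemma \ref{rigid} with all $q_i=1$ gives
$$|\langle D_P^*\Psi,F \rangle| \le \nU{D_PF} \le C_1\nU{F}+C_1\varepsilon\ns{F}$$
for an absolute constant $C_1$. The right-hand side is the support function of the sum of the convex sets $\{\ns{\cdot} \le C_1\}$ and $\{\nU{\cdot} \le C_1\varepsilon\}$. By the Hahn--Banach theorem, $D_P^*\Psi$ lies in this sum.
\end{proof}

We fix one such choice for each $\Psi$ and call it the \emph{lift} of $\Psi$. Since $D_P^*$ is linear, Lemma \ref{lift} shows that $U_P$ is linear, and adjoint to $D_P$, up to errors of relative size $O(\varepsilon)$. Precisely,
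\begin{equation}
\label{linear}
\begin{gathered}
\Big\|U_P\sum_i z_i\Psi_i-\sum_i z_iU_P\Psi_i\Big\|_{\mathrm{u}} \lesssim \varepsilon\sum_i|z_i|\ns{\Psi_i}, \\
\langle U_P\Psi,F \rangle=\langle \Psi,D_PF \rangle+O(\varepsilon\ns{\Psi}\ns{F}).
\end{gathered}
\end{equation}
The operators $D_P$ commute exactly with each other. The remaining commutation relations hold approximately.

\begin{lema}
\label{commute}
Let $\Psi$ have height $Z$, with $\tau Z \ge R^9$, and let $\ns{\Psi} \le A$. For any bins $P,P'$, not necessarily distinct,
\begin{gather*}
\nU{D_P\Psi}+\nU{U_P\Psi} \lesssim \nU{\Psi}+\varepsilon A, \\
\nU{U_{P'}U_P\Psi-U_PU_{P'}\Psi}+\nU{D_{P'}U_P\Psi-U_PD_{P'}\Psi} \lesssim \varepsilon A.
\end{gather*}
\end{lema}

\begin{proof}
The first line follows from Lemmas \ref{rigid} and \ref{lift} and the bound $\nU{D_P^*F} \le 2\nU{F}$. In the same way, both $U_{P'}U_P\Psi$ and $U_PU_{P'}\Psi$ are within $O(\varepsilon A)$ of $D_P^*D_{P'}^*\Psi$ in the uniformity norm.

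For the last term, apply Lemma \ref{rigid} to $F=D_P^*\Psi-U_P\Psi$, which has $\nU{F} \lesssim \varepsilon A$. For $q \in P'$ we have
$$\delta_qF^{(q)}=\E_{p \in P}1_{p \neq q} \, g(p)\delta_p^*\delta_q\Psi-\delta_qU_P\Psi.$$
The missing term $p=q$ has weight at most $\varepsilon^2$, and $\nU{\delta_q^*\delta_q\Psi} \lesssim A$. Multiplying by $\overline{g(q)}$ and averaging over $q$ gives $\nU{D_P^*D_{P'}\Psi-D_{P'}U_P\Psi} \lesssim \varepsilon A$. Lemma \ref{lift} allows us to replace $D_P^*$ by $U_P$.
\end{proof}

\section{General setting}
\label{setting}

We now choose the ranges of primes. Let $a=10^{-3}$ and define $y_0<y_1<\dots<y_{J+1}$ by
$$y_{j+1}=y_j^{1+a}, \qquad y_J^{1+4a}=\log X, \qquad y_2 \le (\log H)^{1/2}<y_3.$$
The last condition determines $J$, and it implies $y_0 \ge (\log H)^{1/3}$. For $1 \le j \le J$, let $\cP_j$ be the set of primes with $y_j<\log p \le y_{j+1}$, and put $\cL_j=\sum_{p \in \cP_j}1/p \sim \log y_j$. We divide $\cP_j$ into bins by cutting $(y_j,y_{j+1}]$ into equal intervals of length $\sim \theta_j:=y_j^{-6a}$. By the prime number theorem, the weight of a prime $p \in \cP_j$ in its bin is at most $y_j^2/p$. An average $\E_P$ over the bins of $\cP_j$ gives $P$ the weight $\cL_j^{-1}\sum_{p \in P}1/p$.

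The number of primes of $\cP_j$ by which we shall lift is
$$\ell_0=0, \qquad \ell_j=4\lceil y_j^{3a} \rceil \quad (1 \le j<J), \qquad \ell_J=4\lceil y_J^{5a} \rceil.$$
For $0 \le j<J$ these choices give
\begin{equation}
\label{sizes}
\ell_jy_{j+1}+y_{j+2}\log y_{j+2} \le \frac{\log X}{100}, \qquad \tau X e^{\ell_jy_j/2} \ge \exp(y_{j+2}\log y_{j+2}).
\end{equation}

\begin{notation}
\label{support}
Every test function below is obtained from a function supported on $[X,3X]$ by taking linear combinations and applying, for each $j$, a total of $O(\ell_j)$ dilations and lifts from $\cP_j$. Each of these operations divides or multiplies the height by the left endpoint of the bin, and widens the support by a factor $1+O(\theta_j+\tau)$. Since $\sum_j\ell_j(\theta_j+\tau)$ tends to $0$ as $H \to \infty$, all the test functions of height $Z$ that occur are supported on $[Z/2,4Z]$. We write $W=[X/2,4X]$.
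\end{notation}

We need the usual control of Fourier coefficients by the $U^2$ norm. Put
$$\square_{h,h'}F(n)=F(n)\overline{F(n+h)}\,\overline{F(n+h')}F(n+h+h').$$

\begin{lema}
\label{U2}
If $F$ has height $Z$ and $1 \le L \le Z$, then
$$\|F\|_{[L]}^4 \lesssim \frac{1}{ZL^2}\sum_{|h|,|h'| \le 3L}\left|\sum_n \square_{h,h'}F(n)\right|.$$
\end{lema}

\begin{proof}
For $x \in \Z$ let $F_x=F1_{(x,x+3L]}$, and let $s(x)$ be the supremum of $|\sum_{n \in I}F_x(n)e(\alpha n)|$ over $\alpha$ and intervals $I$. Then $\|F\|_{[L]} \lesssim (ZL)^{-1}\sum_x s(x)$. By Plancherel's identity and H\"older's inequality, $s(x) \lesssim L^{1/4}\|\widehat{F_x}\|_{L^4(\R/\Z)}$. Now apply H\"older's inequality in $x$, expand the fourth power and sum over $x$ first.
\end{proof}

The next lemma shows that dilating by a random product of primes preserves inner products. The product is allowed to be much larger than the cells, and this will be essential.

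\begin{lema}
\label{isometry}
Let $1 \le j \le J$ and $y=y_j$. Let $P_1,\dots,P_k$ be bins of $\cP_j$, with $k \le y^{1/2}$ and $ky_{j+1} \le (\log X)/100$. Let $d=p_1 \cdots p_k$, where the $p_i \in P_i$ are chosen independently. If $F,F'$ have height $Z \ge X^{1/2}$ and $\tau Z \ge e^y$, then
$$\E\langle \delta_dF,\delta_dF' \rangle=\langle F,F' \rangle+O(e^{-y/5}\ns{F}\ns{F'}).$$
\end{lema}

\begin{proof}
The probability that $d$ is not squarefree is at most $y^3e^{-y}$, so we may discard those $d$. Put $\nu(n)=\E \, 1_{d \text{ squarefree}} \, d1_{d|n}$. It suffices to prove $\|f\|_{[L]} \lesssim e^{-y/5}$, where $L=e^y$ and $f$ is the restriction of $\nu-1$ to an interval of height $Z$.

Let $h_1,\dots,h_s$ be some of the four shifts $0,h,h',h+h'$, with $|h|,|h'| \le 3L$. The sum of $\prod_i\nu(n+h_i)$ over an interval of length $N$ is $\mathfrak{S}N+O(X^{1/25})$. Here $\mathfrak{S}$ is the expectation, over independent copies $d_1,\dots,d_s$ of $d$, of $d_1\cdots d_s/[d_1,\dots,d_s]$ on the event that the $d_i$ are squarefree and the conditions $d_i \mid n+h_i$ are compatible.

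The event that $d_1\cdots d_s$ is squarefree gives $\mathfrak{S} \ge 1-O(y^3e^{-y})$. For an upper bound, note that a squarefree number $m$ divides $d$ with probability at most $\prod_{p|m}y^3/p$. Let $S_p=\{i:p \mid d_i\}$. A prime with $|S_p| \ge 2$ contributes a factor $p^{|S_p|-1}$ and forces the $h_i$, $i \in S_p$, to be congruent mod $p$. There are at most $2k$ such primes. Summing over the possible sets $S_p$ we get
$$\mathfrak{S} \le \sum_{\mathcal{Q}} \prod_{p \in \mathcal{Q}}\frac{11y^{12}}{p},$$
where $\mathcal{Q}$ runs over the sets of at most $2k$ primes of $\cP_j$, each of which divides a difference between two of the shifts. In all cases this gives $\mathfrak{S} \le y^{O(k)}$. If the four shifts are distinct, only $O(1)$ primes are available, and so $\mathfrak{S}=1+O(y^{12}e^{-y})$.

When the shifts are distinct, the main terms cancel on expanding $\square_{h,h'}f$. The other pairs $(h,h')$ form a proportion $O(1/L)$ of the total. Lemma \ref{U2} thus gives $\|f\|_{[L]}^4 \lesssim y^{O(k)}e^{-y}+X^{-1/3} \lesssim e^{-4y/5}$.
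\end{proof}

\section{Changing the primes}
\label{change}

In this section we pass from a test function adapted to $\cP_j$ to one adapted to $\cP_{j+1}$. We start by saying what adapted means.

\begin{defi}
Let $0 \le j \le J$ and $\ell=\ell_j$. A \emph{$j$-family of height $Z$} is a collection $\Psi=(\Psi_{\bP})$, indexed by the tuples $\bP=(P_1,\dots,P_\ell)$ of bins of $\cP_j$, in which $\Psi_{\bP}$ has height $ZP_1\cdots P_\ell$. Thus a $0$-family is a single function. The sparse and uniformity norms of a family are the maxima of those of its members, and operators act on each member separately.
\end{defi}

Let $(p_i,u_i)$, $1 \le i \le \ell$, be independent random variables. Here $p_i \in \cP_j$ is chosen with probability proportional to $1/p_i$, while $u_i$ has modulus $1$ and conditional mean $\overline{g(p_i)}$. Writing $P_i$ for the bin of $p_i$, we define a random function of height $Z$ and its mean,
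$$\Psi^{\downarrow}=\prod_{i=1}^{\ell}(u_i\delta_{p_i}) \, \Psi_{\bP}, \qquad \pr\Psi=\E\Psi^{\downarrow}=\E_{\bP}D_{P_1}\cdots D_{P_\ell}\Psi_{\bP}.$$
Let $\E_T$ denote averaging over the variables with index in $T$, and put $\Delta_S=\prod_{i \in S}(1-\E_{\{i\}})$. For any Hermitian form and any random vectors $Y,Y'$ we have
\begin{equation}
\label{expand}
\E\langle \Delta_SY,\Delta_SY' \rangle=\sum_{T \subseteq S}(-1)^{|T|} \, \E\langle \E_TY,\E_TY' \rangle.
\end{equation}
The quantity we shall keep bounded during the iteration is $B(\Psi):=B(\Psi,\Psi)$, where
$$B(\Psi,\Psi')=\sum_{|S| \le \ell/2}(-1)^{|S|} \, \E\langle \Delta_S\Psi^{\downarrow},\Delta_S\Psi'^{\downarrow} \rangle.$$

\begin{lema}
\label{bonferroni}
For every $j$-family $\Psi$,
$$\|\pr\Psi\|_2^2 \le B(\Psi) \le \|\pr\Psi\|_2^2+\sum_{|S|=\ell/2}\E\|\Delta_S\Psi^{\downarrow}\|_2^2.$$
In particular, $B$ is positive semidefinite.
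\end{lema}

\begin{proof}
The operators $1-\E_{\{i\}}$ are commuting orthogonal projections on the space of random functions. Consider a joint eigenspace on which exactly $n$ of them equal $1$, and note that $r=\ell/2$ is even. There $\sum_{|S| \le r}(-1)^{|S|}\Delta_S$ acts as $1$ if $n=0$ and as $\binom{n-1}{r}$ otherwise, while $\sum_{|S|=r}\Delta_S$ acts as $\binom{n}{r}$. The projection onto the eigenspace with $n=0$ is $\E$.
\end{proof}

\begin{notation}
Until Corollary \ref{iterate} we fix $0 \le j<J$ and write
$$y=y_j, \quad \ell=\ell_j, \quad \ell'=\ell_{j+1}, \quad \cL=\cL_{j+1}, \quad \gamma=1/2000, \quad K=\lfloor \gamma\cL/2 \rfloor.$$
We use Section \ref{lifts} with $R=e^{y_{j+2}}$ and $\varepsilon=e^{-y/3}$. A $j$-family is \emph{admissible} if it has height at least $X/R^{K+1}$ and sparse norm at most $\exp(O(\sqrt{y}))$. A quantity is \emph{negligible} if it is at most $\exp(-y/5+O(\sqrt{y}))$. We write $\approx$ between two numbers if their difference is negligible, and between two functions or families if the uniformity norm of their difference is negligible.

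All expressions below involve $O(\ell+\ell')=O(\sqrt{y})$ operators, and their coefficients have total size $\exp(O(\sqrt{y}))$. By Section \ref{lifts}, each operator $D_P$ or $U_P$ multiplies sparse norms and errors by $O(1)$. So, up to $\approx$, these operators are linear and commute.
\end{notation}

The form $B$ is defined in terms of functions whose cells may be too short to contain an integer. The point of truncating at $|S| \le \ell/2$ is that $B$ can nevertheless be computed at heights where Section \ref{lifts} applies.

\begin{lema}
\label{rules}
Let $P$ be a bin of $\cP_{j+1}$. The following hold whenever all the $j$-families involved are admissible.
\begin{enumerate}[(i)]
\item If $\Psi \approx 0$, then $B(\Psi,\Psi') \approx 0$.
\item $B(U_P\Psi,\Psi') \approx B(\Psi,D_P\Psi')$.
\item $\E_{p \in P}B(\delta_p\Psi,\delta_p\Psi') \approx B(\Psi,\Psi')$.
\end{enumerate}
\end{lema}

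\begin{proof}
For $|T| \le \ell/2$, let $\Psi^T$ be the average of $(\prod_{i \in T}D_{P_i})\Psi_{\bP}$ over the bins $P_i$ with $i \in T$. It depends on the remaining bins, and
$$\E_T\Psi^{\downarrow}=\prod_{i \notin T}(u_i\delta_{p_i}) \, \Psi^T.$$
By (\ref{sizes}), the height $Z$ of $\Psi^T$ satisfies $Z \ge X^{1/2}$ and $\tau Z \ge R^9$. Since $|u_i|=1$, Lemma \ref{isometry} removes the dilations with $i \notin T$. By (\ref{expand}) we obtain
$$B(\Psi,\Psi') \approx \sum_{|T| \le \ell/2}b_T \, \E\langle \Psi^T,\Psi'^T \rangle,$$
with fixed integers $|b_T| \le 2^\ell$.

If $\Psi \approx 0$, then $\Psi^T \approx 0$ by Lemma \ref{commute}, which gives (i). The same lemma gives $(U_P\Psi)^T \approx U_P\Psi^T$, while $(D_P\Psi')^T=D_P\Psi'^T$, so (ii) follows from (\ref{linear}). Finally $(\delta_p\Psi)^T=\delta_p\Psi^T$, so (iii) follows from Lemma \ref{isometry} with $k=1$.
\end{proof}

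We now define
$$M=\E_P \, D_PU_P,$$
where the average is over the bins of $\cP_{j+1}$. This operator preserves heights. For a polynomial $f(x)=\sum_if_ix^i$ we put $f(M)\Psi=\sum_if_iM^i\Psi$. By Lemma \ref{rules} (i), (ii) and the relation $D_PU_P \approx U_PD_P$, we have
\begin{equation}
\label{normal}
B(M\Psi,\Psi') \approx \E_PB(U_P\Psi,U_P\Psi') \approx \E_PB(D_P\Psi,D_P\Psi') \approx B(\Psi,M\Psi').
\end{equation}
So $M$ behaves like a self-adjoint operator. The next lemma says that it also behaves as if its spectrum lay in $[0,1]$.

\begin{lema}
\label{spectral}
Let $\Psi$ be an admissible $j$-family of height $X$. Let $f$ be a real polynomial of degree $O(\ell')$, with $|f| \le e^{O(\ell')}$ on $[0,1]$. Then, up to a negligible error, $B(f(M)\Psi,\Psi)$ is a real number not exceeding $B(\Psi)\max_{[0,1]}f$.
\end{lema}

\begin{proof}
By the Markov--Luk\'acs theorem \cite[Theorem 1.21.1]{Sz}, a polynomial that is nonnegative on $[0,1]$ has the form $h_1^2+x(1-x)h_2^2$ or $xh_1^2+(1-x)h_2^2$, where the $h_i$ are real polynomials of no larger degree. Now $1=x+(1-x)$ and $x(1-x)=x(1-x)^2+(1-x)x^2$. Hence $\max_{[0,1]}f-f$ is a sum of at most four terms $xh^2$ or $(1-x)h^2$. Each $h$ has degree $O(\ell')$ and size $e^{O(\ell')}$ on $[1/4,3/4]$, so its coefficients are $e^{O(\ell')}$.

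Put $\Theta=h(M)\Psi$. By (\ref{normal}), a term of the first kind contributes $\E_PB(D_P\Theta) \ge 0$, and a term of the second kind contributes $B(\Theta)-\E_PB(D_P\Theta)$, up to negligible errors. By Cauchy--Schwarz and Lemma \ref{rules} (iii),
$$B(D_P\Theta) \le \E_{p \in P}B(\delta_p\Theta) \approx B(\Theta).$$
So both contributions are nonnegative up to negligible errors.
\end{proof}

Say that a multiplicative function $G$ with $|G| \le 1$ is \emph{close to $g$ on $\cP_i$} if
$$\sum_{p \in \cP_i}\frac{|G(p)-g(p)|^2}{p} \le \gamma^2\cL_i.$$
We can now carry out one step of the iteration.

\begin{prop}
\label{step}
Let $\Psi$ be a $j$-family of height $X$ with $\ns{\Psi} \le \exp(\sqrt{y})$ and $B(\Psi) \le 3$. Then there is a $(j+1)$-family $\Psi'$ of height $X$ with
$$\ns{\Psi'} \le e^{O(\ell')}\ns{\Psi}, \qquad B(\Psi') \le B(\Psi)+1/y,$$
such that $|\langle G,\pr\Psi-\pr\Psi' \rangle| \lesssim y^{-c}$ for every $G$ close to $g$ on $\cP_{j+1}$.
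\end{prop}

\begin{proof}
Put $N=2^{15}\ell'$. Let $\phi(x)$ be the probability of at least $127N/128$ successes in $N$ independent trials with success probability $x$. This is a polynomial of the form $\phi(x)=x^{\ell'}\phi_1(x)$. Markov's inequality, applied to the number of $\ell'$-tuples of successes, gives
$$0 \le \phi_1 \le \binom{N}{\ell'}\binom{127N/128}{\ell'}^{-1} \le 2^{\ell'} \quad \text{on } [0,1].$$
Hoeffding's inequality gives $\phi \le e^{-4\ell'}$ on $[0,63/64]$ and $1-\phi \le e^{-\ell'}$ on $[255/256,1]$. Therefore, for $x \in [0,1]$ and $0 \le k \le K$,
\begin{equation}
\label{cutoff}
x^{\ell'}(1-x)^{\ell'/2}\phi_1(x)^2 \le 4^{-\ell'}, \qquad x^k(1-\phi(x))^2 \le (255/256)^k.
\end{equation}

For each tuple $\bP=(P_1,\dots,P_{\ell'})$ of bins of $\cP_{j+1}$ we define
$$\Psi'_{\bP}=\pr\left(U_{P_1}\cdots U_{P_{\ell'}}\phi_1(M)\Psi\right).$$
The bound on $\ns{\Psi'}$ is immediate. Let $(p_i,u_i)$, $1 \le i \le \ell'$, now be the random variables attached to $\cP_{j+1}$. Dilations commute with $\pr$, so $\Psi'^{\downarrow}=\pr Y$, where $Y$ is the random $j$-family
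$$Y=\prod_{i=1}^{\ell'}(u_i\delta_{p_i}) \, U_{P_1}\cdots U_{P_{\ell'}}\phi_1(M)\Psi.$$

We first bound $B(\Psi')$. For $T \subseteq \{1,\dots,\ell'\}$ we have $\E_TY=\prod_{i \notin T}(u_i\delta_{p_i})Y^T$, where $Y^T$ is obtained by applying $\prod_{i \in T}D_{P_i}$ to the lifted family and averaging over these bins. Using Lemma \ref{rules} (iii) once for each $i \notin T$ we get $\E B(\E_TY) \approx \E B(Y^T)$. Moving each $D_{P_i}$ next to $U_{P_i}$ gives
$$Y^T \approx \Big(\prod_{i \notin T}U_{P_i}\Big)M^{|T|}\phi_1(M)\Psi.$$
In particular $\E Y \approx \phi(M)\Psi$. By (\ref{normal}), each remaining lift accounts for one more factor $M$ in $\E B(Y^T)$. Hence
$$\E B(\E_TY) \approx B\big((x^{\ell'+|T|}\phi_1^2)(M)\Psi,\Psi\big).$$
For $|S|=\ell'/2$, Lemma \ref{bonferroni} and (\ref{expand}) now give
$$\E\|\Delta_S\Psi'^{\downarrow}\|_2^2 \le \E B(\Delta_SY) \approx B\big((x^{\ell'}(1-x)^{\ell'/2}\phi_1^2)(M)\Psi,\Psi\big).$$
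By Lemma \ref{spectral} and (\ref{cutoff}), this is at most $3 \cdot 4^{-\ell'}$ up to a negligible error. In the same way $\|\pr\Psi'\|_2^2 \le B(\E Y) \approx B(\phi^2(M)\Psi,\Psi)$, which is at most $B(\Psi)$ up to a negligible error. There are at most $2^{\ell'}$ sets $S$, so the upper bound of Lemma \ref{bonferroni} gives $B(\Psi') \le B(\Psi)+1/y$.

It remains to estimate $\langle G,\pr\Xi \rangle$, where $\Xi=\Psi-\E Y \approx (1-\phi)(M)\Psi$. By (\ref{normal}), Lemma \ref{spectral} and (\ref{cutoff}),
\begin{equation}
\label{decay}
\E_{P_1,\dots,P_k}B(D_{P_1}\cdots D_{P_k}\Xi) \lesssim (255/256)^k \qquad (0 \le k \le K).
\end{equation}
In particular $\|\pr\Xi\|_2 \lesssim 1$.

We factor out $K$ primes by a form of Ramar\'e's identity. Let $\omega(m)$ be the number of primes of $\cP_{j+1}$ dividing $m$, and put
$$G_1(m)=\frac{G(m)\cL^K1_{\omega(m) \ge (1-\gamma)\cL}}{(\omega(m)+1)\cdots(\omega(m)+K)}, \qquad G_2(n)=\frac{1}{\cL^K}\sum_{p_1\cdots p_Km=n}G(p_1)\cdots G(p_K)G_1(m),$$
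where the $p_i$ run over $\cP_{j+1}$. Then $|G_1| \le (1-\gamma)^{-K}$ and $|G_2| \le 2^K$. If $n$ has no repeated prime factor from $\cP_{j+1}$, then $G_2(n)=G(n)1_{\omega(n) \ge (1-\gamma)\cL+K}$. The integers that do have such a factor form a proportion $O(e^{-y})$ of $W$. We also have the standard bound $\sum_{n \le 4X}z^{\omega(n)} \lesssim Xe^{(z-1)\cL}$ for $0<z \le 1$ \cite[Chapter III.3]{Te}. Taking $z=1-\gamma/2$, it shows that the integers with $\omega(n)<(1-\gamma/2)\cL$ form a proportion $O(e^{-c\cL})$ of $W$. Hence $\|(G-G_2)1_W\|_2 \lesssim y^{-c}$, and we may replace $G$ by $G_2$.

Let $D_P^G=\E_{p \in P}\overline{G(p)}\delta_p$. By Cauchy--Schwarz and Lemma \ref{bonferroni},
\begin{align*}
|\langle G_2,\pr\Xi \rangle| &=\left|\E_{P_1,\dots,P_K}\langle G_1,\pr(D^G_{P_1}\cdots D^G_{P_K}\Xi) \rangle\right| \\
&\lesssim (1-\gamma)^{-K}\left(\E_{P_1,\dots,P_K}B(D^G_{P_1}\cdots D^G_{P_K}\Xi)\right)^{1/2}.
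\end{align*}
Write $D_P^G=D_P+E_P$. For an admissible family $\Theta$ of height at least $X/R^K$, Cauchy--Schwarz, Lemma \ref{rules} (iii) and the closeness of $G$ to $g$ give $\E_PB(E_P\Theta) \le \gamma^2B(\Theta)$, up to a negligible error. We expand the product, use Minkowski's inequality, remove the factors $E_{P_i}$ one at a time and apply (\ref{decay}). The result is
$$|\langle G_2,\pr\Xi \rangle| \lesssim \left(\frac{\sqrt{255/256}+\gamma}{1-\gamma}\right)^K+e^{-y/20}.$$
The fraction is less than $1$ and $K \gtrsim \log y$, so this is $O(y^{-c})$.
\end{proof}

A basic function $\Phi$ supported on $[X,3X]$ is a $0$-family with $B(\Phi)=\|\Phi\|_2^2 \le 2$. We have $\sum_{i \le j}\ell_i \lesssim \ell_j$, $\sum_j1/y_j \le 1$ and $\sum_jy_j^{-c} \lesssim y_0^{-c}$. So Proposition \ref{step} can be applied for $j=0,\dots,J-1$ in turn, with the following outcome.

\begin{coro}
\label{iterate}
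For every basic function $\Phi$ supported on $[X,3X]$ there is a $J$-family $\Psi$ of height $X$, with $\ns{\Psi} \le e^{O(\ell_J)}$ and $\|\pr\Psi\|_2 \le 2$, such that
$$|\langle G,\Phi-\pr\Psi \rangle| \lesssim (\log H)^{-c}$$
for every $G$ that is close to $g$ on each of $\cP_1,\dots,\cP_J$.
\end{coro}

\section{The last scale}
\label{last}

We now show that the function $\pr\Psi$ of Corollary \ref{iterate} essentially involves only a bounded number of primitive characters. In this section $y=y_J$, $\ell=\ell_J$ and $\theta=\theta_J$. We also set
$$Q=\exp((\log X)^{6a}), \qquad T_0=X^{21/10}.$$
Then $y^{O(\ell)}=Q^{o(1)}$ as $X \to \infty$, every prime of $\cP_J$ exceeds $Q$, and every product of $\ell/2$ such primes exceeds $X^{10}$.

We use the following standard consequence of the Vinogradov--Korobov region \cite[\S 9.5]{Mo} and the Landau--Page theorem. Let $\chi$ be primitive of conductor at most $Q^2$, let $|t| \le X^3$ and let $\exp((\log X)^{9/10}) \le x \le X$. Then
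\begin{equation}
\label{VK}
\sum_{p \le x}\chi(p)p^{it}\log p=1_{\chi=1}\frac{x^{1+it}}{1+it}+O\left(x\exp(-(\log X)^{1/10})\right),
\end{equation}
except possibly for one real character $\chi_1 \neq 1$. For that character the main term is $-x^{\beta+it}/(\beta+it)$, for some fixed $\beta \in (1/2,1)$.

For a character $\chi$ of modulus $q \le Q$, not necessarily primitive, put
$$e_\chi(n)=\varphi(q)^{-1/2}\sum_{b \bmod q}\overline{\chi}(b)e(bn/q).$$
These periodic functions are orthonormal with respect to the mean value, and they span the same space as the $e(bn/q)$ with $q \le Q$. Moreover $e_\chi(dn)=\chi(d)e_\chi(n)$ if $(d,q)=1$.

\begin{prop}
\label{top}
Let $\Psi$ be as in Corollary \ref{iterate}, and let $G=O(1)$ be supported on $W$. Suppose that, for every primitive $\chi^*$ and every $|t| \le T_0$,
$$\sum_{\chi}|\langle G,e_\chi n^{it} \rangle|^2 \le E^2,$$
where $\chi$ runs over the characters of modulus at most $Q$ induced by $\chi^*$. Then
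$$|\langle G,\pr\Psi \rangle| \lesssim E(\log X)^{3a}+(\log X)^{-1}.$$
\end{prop}

\begin{proof}
We begin by removing the minor arcs. Fix $\bP$, and put $D=D_{P_1}\cdots D_{P_\ell}$ and $Z=XP_1\cdots P_\ell$, so that $\log Z \le (\log X)^2$. Write $\Psi_{\bP}$ as $A=e^{O(\ell)}$ times an average of basic functions. By Dirichlet's theorem, each frequency that occurs has the form
$$\alpha=b/q+\beta, \qquad (b,q)=1, \qquad q \le \tau^2Z/Q, \qquad |\beta| \le Q/(q\tau^2Z).$$

Let $|f| \le 1$ have height $X$. Splitting the bins into two halves shows that $D^*f$ is a Dirichlet convolution $f_1*f_2$, where $f_i$ has height $Z_i \ge X^{10}$ and $Z_1Z_2=Z$. An integer of size $O(Z)$ has $O((\log X)^2)$ prime factors, so $f_1$, $f_2$ and $D^*f$ are all bounded by $y^{O(\ell)}$.

Let $I$ be a subinterval of a cell and suppose $q>Q$. In the sum of $f_1(n_1)f_2(n_2)e(\alpha n_1n_2)$ over $n_1n_2 \in I$, only $O(1/\tau)$ pairs of cells contribute. These cells have lengths $\sim N_i:=\tau Z_i$. By Cauchy--Schwarz in $n_1$, the square of the contribution of one pair is at most
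$$Q^{o(1)}N_1N_2\sum_{|h| \lesssim N_2}\min(N_1,\|\alpha h\|^{-1}) \le Q^{o(1)}N_1N_2\left(\frac{N_1N_2}{q}+N_1+N_2+q\right).$$
This is at most $Q^{-1+o(1)}(\tau^2Z)^2$, so the whole sum is at most $Q^{-1/2+o(1)}\tau Z$. Hence discarding all the pieces with $q>Q$ changes $\langle f,D\Psi_{\bP} \rangle$ by at most $Q^{-1/2+o(1)}$.

In the remaining pieces we replace $1_I$ by a smooth minorant that differs from it only within $\tau Z/Q$ of the endpoints. By the bound on $D^*f$, this changes $\langle f,D\Psi_{\bP} \rangle$ by at most $Q^{-1+o(1)}$. Since $f$ was arbitrary and all the functions involved are bounded by $A$, the total change in $D\Psi_{\bP}$ has $L^2$ norm at most $Q^{-1/7}$.

We have thus replaced $\Psi_{\bP}$ by a function $\sum_\chi e_\chi(n)\Psi_{\bP,\chi}(n)$, where $\chi$ runs over the characters of modulus at most $Q$. The $\Psi_{\bP,\chi}$ are smooth functions of a real variable $x \sim Z$, and
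$$\sum_\chi|\Psi_{\bP,\chi}(x)|^2 \le A^2, \qquad x^k\Psi_{\bP,\chi}^{(k)}(x)=O_k\big(A(QX^2)^k\big).$$
Consequently $\pr\Psi$ is within $Q^{-1/7}$ in $L^2$ of $\sum_\chi e_\chi\Phi_\chi$, where
$$\Phi_\chi(x)=\E\prod_{i=1}^{\ell}\big(\overline{g(p_i)}\chi(p_i)\big) \, \Psi_{\bP,\chi}(p_1\cdots p_\ell x)$$
is supported on $W$.

We next pass to Mellin transforms, normalised so that $F(x)=\int\widetilde{F}(t)x^{it}dt$. Put
$$\lambda_P(\chi,t)=\E_{p \in P}\overline{g(p)}\chi(p)p^{it}, \qquad \Lambda(\chi,t)=\E_P|\lambda_P(\chi,t)|^2.$$
These depend only on $t$ and on the primitive character inducing $\chi$. We have $\widetilde{\Phi}_\chi=\E_{\bP}\widetilde{\Psi}_{\bP,\chi}\prod_i\lambda_{P_i}$, so by Cauchy--Schwarz and Plancherel,
\begin{equation}
\label{mellin}
|\widetilde{\Phi}_\chi(t)| \le \Lambda(\chi,t)^{\ell/2}s_\chi(t), \qquad \text{where } \sum_\chi\int s_\chi(t)^2dt \lesssim A^2.
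\end{equation}
The bounds on the derivatives give $\sum_\chi\int_{|t|>T_0}|\widetilde{\Phi}_\chi| \lesssim X^{-1}$. The Dirichlet polynomial $\prod_i\lambda_{P_i}$ is supported on integers $d \ge T_0$. Its coefficients are at most $y^{O(\ell)}/d$, and their absolute values add up to at most $1$. The mean value theorem therefore gives $\int_{|t| \le T_0}\Lambda^\ell \le y^{O(\ell)}$. By (\ref{mellin}) we get $\sum_\chi\int|\widetilde{\Phi}_\chi| \le Q^3$.

For $|t|,|t'| \le T_0$ we have
$$\langle 1_We_\chi n^{it},e_{\chi'}n^{it'} \rangle=1_{\chi=\chi'}\int_Wx^{i(t-t')}\frac{dx}{x}+O(X^{-1/20}).$$
For $|t-t'| \le X^{1/2}$ this follows by comparing with an integral in each residue class. Otherwise it follows from van der Corput's third derivative estimate \cite[Chapter I.6]{Te}, which saves $X^{1/12}$ in the sum of $e(\alpha n)n^{i(t-t')}$. Hence, for every measurable set $\mathcal{Y}$ of pairs $(\chi,t)$ with $|t| \le T_0$, the function
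$$\Phi_{\mathcal{Y}}(n)=1_W(n)\sum_\chi e_\chi(n)\int_{(\chi,t) \in \mathcal{Y}}\widetilde{\Phi}_\chi(t)n^{it}dt$$
satisfies
$$\|\Phi_{\mathcal{Y}}\|_2^2=\sum_\chi\int_W\left|\int_{(\chi,t) \in \mathcal{Y}}\widetilde{\Phi}_\chi(t)x^{it}dt\right|^2\frac{dx}{x}+O(X^{-1/30}).$$
We use this twice. Taking all pairs, and recalling that $\|\pr\Psi\|_2 \le 2$, we get $\sum_\chi\int|\widetilde{\Phi}_\chi|^2 \lesssim 1$. Next, let $V>0$ be an absolute constant with $A^2V^\ell \le e^{-\ell}$. By (\ref{mellin}), the set $\mathcal{Y}=\{\Lambda \le V\}$ has $\|\Phi_{\mathcal{Y}}\|_2 \lesssim (\log X)^{-1}$.

We apply Cauchy--Schwarz to the remaining pairs and use the hypothesis on $G$. This gives
$$|\langle G,\pr\Psi \rangle| \lesssim E|\mathcal{X}|^{1/2}+(\log X)^{-1},$$
where $\mathcal{X}$ is the set of pairs $(\chi,t)$ with $\chi$ primitive of conductor at most $Q$, $|t| \le T_0$ and $\Lambda(\chi,t)>V$. Here $|\mathcal{X}|$ is its total measure in $t$. Since $\theta^{-1/2} \le (\log X)^{3a}$, it remains to show that $|\mathcal{X}| \lesssim 1/\theta$.

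Call two pairs \emph{distant} if $\chi\overline{\chi'}$ is induced by neither $1$ nor $\chi_1$, or if $|t-t'| \ge C_2/\theta$. If $C_2$ is a large enough constant, then (\ref{VK}) gives
$$\left|\E_{p \in P}\chi(p)\overline{\chi'}(p)p^{i(t-t')}\right| \le V/2$$
for distant pairs and every bin $P$ of $\cP_J$. Given $k$ pairwise distant elements of $\mathcal{X}$, Bombieri's form of Bessel's inequality shows that the sum of $|\lambda_P|^2$ over them is at most $1+kV/2$. Averaging over $P$ we get $kV \le 1+kV/2$, so $k \le 2/V$. A maximal collection of this kind shows that $\mathcal{X}$ is covered by $O(1)$ intervals of length $O(1/\theta)$.
\end{proof}

\section{Finding the character}
\label{character}

In this section we approximate $g$ by a simpler function and deduce Theorem \ref{main}. Call an integer \emph{smooth} if all its prime factors are at most $Q$, and \emph{rough} if they all exceed $Q$. The letters $s$ and $r$ denote smooth and rough integers respectively. For $\chi$ primitive of conductor at most $Q$ and $t \in \R$, define a multiplicative function by
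$$g_{\chi,t}(sr)=g(s)\chi(r)r^{it}.$$
Let $m(\chi,t)$ and $m'(\chi,t)$ be the parts of the sum in (\ref{pret}) with $p>Q$ and $p \le Q$ respectively.

We need two results of Granville and Soundararajan on a multiplicative function $f$ with $|f| \le 1$. The first is their form of Hal\'asz's theorem \cite[Corollary 1]{GS}. For $T \ge 1$,
\begin{equation}
\label{halasz}
\frac{1}{x}\sum_{n \le x}f(n) \lesssim (1+\mu)e^{-\mu}+\frac{1}{T}+\frac{\log\log x}{\log x}, \qquad \mu=\min_{|t| \le 2T}\sum_{p \le x}\frac{1-\Re f(p)p^{-it}}{p}.
\end{equation}
The second is a special case of \cite[Theorem 4]{GS}. Let $t_f$ maximise $|\prod_{p \le x}\sum_{k \ge 0}f(p^k)p^{-k(1+it)}|$ over $|t| \le 2\log x$. Then, for $1 \le w \le \exp(2(\log x)^{1/4})$,
\begin{equation}
\label{lipschitz}
\frac{1}{x}\sum_{n \le x}f(n)n^{-it_f}-\frac{w}{x}\sum_{n \le x/w}f(n)n^{-it_f} \lesssim (\log x)^{-1/4}.
\end{equation}

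\begin{prop}
\label{model}
There are a primitive character $\chi_0$ of conductor at most $Q$, a real number $|t_0| \le 3T_0$ and a complex number $\kappa \lesssim e^{-m(\chi_0,t_0)/2}$ such that
$$\nU{(g-\kappa g_{\chi_0,t_0})1_{[X,3X]}} \lesssim (\log H)^{-c}.$$
\end{prop}

\begin{proof}
Put $w_0=\exp((\log X)^{1/4})$ and $V_Q=\prod_{p \le Q}(1-1/p)$. Rankin's trick gives $\sum_{s>w_0}1/s \lesssim Q^{-2}$. By the fundamental lemma of the sieve, there are $V_Qx(1+O(1/\log X))$ rough numbers up to any $x \ge X^{1/2}$.

Let $\chi$ be primitive of conductor at most $Q^2$, let $|t| \le X^3$, and suppose that $\chi \neq 1$ or $|t| \ge 1$. Then (\ref{VK}) shows that the real part of $\sum\chi(p)p^{it}/p$, taken over $\exp((\log X)^{9/10})<p \le X$, is bounded above. For $\chi_1$ the main term is $-\int e^{-(1-\beta)u}\cos(tu) \, du/u$, which is bounded above by the second mean value theorem. Hence
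\begin{equation}
\label{repel}
\sum_{Q<p \le X}\frac{1-\Re\chi(p)p^{it}}{p} \ge \frac{1}{10}\log\log X-O(1).
\end{equation}

We now choose the parameters. If $m(\chi,t) \ge \frac{1}{50}\log\log X$ for all $\chi$ and all $|t| \le 2T_0$, we take $\kappa=0$, $\chi_0=1$ and $t_0=0$. Otherwise, let $(\chi_0,t_*)$ be a pair for which this fails. By (\ref{repel}) and the triangle inequality for the pretentious distance \cite[Lemma 3.1]{GS2},
\begin{equation}
\label{far}
m(\chi,t) \ge 0.03\log\log X \qquad \text{if } |t| \le 3T_0, \text{ and } \chi \neq \chi_0 \text{ or } |t-t_*| \ge 1.
\end{equation}
Apply (\ref{lipschitz}) with $x=4X$ to the restriction $f$ of $g(n)\overline{\chi_0}(n)n^{-it_*}$ to the rough numbers. Put $t_0=t_*+t_f$ and $m_0=m(\chi_0,t_0)$. By the definition of $t_f$, we have $m_0 \le m(\chi_0,t)+O(1)$ whenever $|t-t_*| \le 2\log X$. So $|t_0-t_*|<1$ by (\ref{far}). We define $\kappa$ by
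$$\sum_{r \le 4X}g(r)\overline{\chi_0}(r)r^{-it_0}=4\kappa V_QX.$$
Then $\kappa=O(1)$, and for $X/(2w_0) \le x \le 4X$ we have
\begin{equation}
\label{mean}
\sum_{r \le x}g(r)\overline{\chi_0}(r)r^{-it_0}=\kappa V_Qx+O(x(\log X)^{-1/4}).
\end{equation}
Summing (\ref{mean}) over $s$, we see that the multiplicative function $sr \mapsto g(r)\overline{\chi_0}(r)r^{-it_0}$ has mean value $\kappa+O((\log X)^{-1/5})$ up to $4X$. By (\ref{halasz}) with $T=\frac12\log X$ we conclude that $\kappa \lesssim e^{-m_0/2}$.

Put $F(r)=g(r)-\kappa\chi_0(r)r^{it_0}$. We claim that, in both cases,
\begin{equation}
\label{rough}
\sum_{r: \, sr \in W}F(r)\overline{\chi^*}(r)r^{-1-it} \lesssim (\log X)^{-1/60}
\end{equation}
for all $s \le w_0$, all $|t| \le T_0$ and all primitive $\chi^*$ of conductor at most $Q$. In the first case this follows from (\ref{halasz}) and partial summation. In the second case, suppose that $\chi^* \neq \chi_0$ or $|t-t_0| \ge (\log X)^{1/50}$. Then we apply (\ref{halasz}) with $T=(\log X)^{1/50}/4$ to each of the two terms of $F$, using (\ref{far}) and (\ref{repel}). For the remaining pairs $(\chi^*,t)$, the claim follows from (\ref{mean}), the count of rough numbers and partial summation.

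We can now check the hypothesis of Proposition \ref{top} for $G=(g-\kappa g_{\chi_0,t_0})1_W$, which equals $g(s)F(r)$ at $sr \in W$. Let $v=\sum_\chi z_\chi e_\chi$, where $\chi$ runs over the characters induced by $\chi^*$ and $\sum|z_\chi|^2=1$. Then $v(sr)=\chi^*(r)v(s)$ and $|v| \le Q$. The mean value of $|v|$ is at most $1$, and it equals $V_Q\sum_s|v(s)|/s$. So (\ref{rough}) gives
$$|\langle G,vn^{it} \rangle| \lesssim (\log X)^{-1/60}\sum_s\frac{|v(s)|}{s}+Q\sum_{s>w_0}\frac{1}{s} \lesssim (\log X)^{6a-1/60}.$$
By duality we may take $E$ of this size.

Finally, let $\Phi$ be basic and supported on $[X,3X]$, and let $\Psi$ be given by Corollary \ref{iterate}. Proposition \ref{top} gives $|\langle G,\pr\Psi \rangle| \lesssim (\log X)^{-1/200}$. Corollary \ref{iterate} gives $|\langle g,\Phi-\pr\Psi \rangle| \lesssim (\log H)^{-c}$, so it remains to bound $\kappa\langle g_{\chi_0,t_0},\Phi-\pr\Psi \rangle$ when $\kappa \neq 0$. We have
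$$\sum_{p \in \cP_j}\frac{|g(p)-g_{\chi_0,t_0}(p)|^2}{p} \le 2m_0,$$
and the sum vanishes unless $y_{j+1}>\log Q$, in which case $\cL_j \gtrsim \log\log X$. So if $m_0 \le c_1\log\log X$, for a small absolute constant $c_1>0$, then $g_{\chi_0,t_0}$ is close to $g$ on every $\cP_j$ and Corollary \ref{iterate} applies again. Otherwise $\kappa \lesssim (\log X)^{-c_1/2}$, and the trivial bound for the inner product suffices.
\end{proof}

The local Fourier coefficients of $g_{\chi,t}$ can be estimated directly.

\begin{prop}
\label{local}
Let $\chi$ be primitive of conductor $q \le Q$, let $1 \le L \le X/100$ and let $|t| \le X^{11/5}/L^2$. Then
$$\|g_{\chi,t}1_{[X,3X]}\|_{[L]}^4 \lesssim \min\left(\frac{X}{|t|^{1/2}L}, \ qe^{-4m'(\chi,t)}, \ q^{-1/40}\right)+\frac{1}{L}+\frac{1}{\log X}.$$
\end{prop}

\begin{proof}
Let $\chi=\prod_{p|q}\chi_p$ be the factorisation into characters of prime power conductor, and put $\chi_p=1$ for $p \nmid q$. We may write $g_{\chi,t}(n)=n^{it}\prod_{p \le Q}F_p(n)$, where $F_p$ is the function on $\Z_p$ given by $F_p(p^ku)=z_{p,k}\chi_p(u)$ for units $u$. Here $|z_{p,k}| \le 1$, $z_{p,0}=1$, and $z_{p,1}=g(p)\overline{\chi}(p)p^{-it}$ if $p \nmid q$.

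We apply Lemma \ref{U2}. The pairs with $\Pi:=hh'(h+h')(h-h')=0$ contribute $O(1/L)$. For the other pairs, put $T_p=\square_{h,h'}F_p$ and $\sigma_p=\int_{\Z_p}T_p$.

We claim that $\prod_{p \le Q}T_p$ has mean value $\prod_{p \le Q}\sigma_p+O(1/\log X)$ on every interval of length $X^{1/2}$. At the cost of an error $O(1/Q)$, we may redefine $F_p$ to be $1$ on the multiples of the first power of $p$ exceeding $Q^2$. Then $T_p$ has period at most $Q^4$. Since $|T_p| \le 1$, Taylor's formula gives
$$\prod_{p \nmid q}T_p=\sum_{|S| \le k}\prod_{p \in S}(T_p-1)+O\Big(\sum_{|S|=k+1}\prod_{p \in S}|T_p-1|\Big),$$
where $S$ runs over sets of primes $p \le Q$ not dividing $q$, and we take $k=\lfloor \log Q \rfloor$. There are $X^{o(1)}$ terms, and each has size and period $X^{o(1)}$, also after multiplication by $\prod_{p|q}T_p$. For $p \nmid q$ we have $T_p=1$ outside four classes mod $p$, so the remainder has mean value $\lesssim (8\sum_{p \le Q}1/p)^{k+1}/(k+1)! \lesssim 1/Q$. The claim now follows from the Chinese remainder theorem.

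Next, $\square_{h,h'}(n^{it})=e^{it\xi(n)}$, where
$$\xi'(x)=\frac{hh'(2x+h+h')}{x(x+h)(x+h')(x+h+h')}$$
is monotone and of size $|hh'|/X^3$ on $[X,3X]$. By our hypothesis on $t$, the function $e^{it\xi}$ varies by $O(X^{-3/10})$ on intervals of length $X^{1/2}$. The first derivative test then gives
$$\frac{1}{X}\left|\sum_n\square_{h,h'}(g_{\chi,t}1_{[X,3X]})(n)\right| \lesssim \min\left(1,\frac{X}{|thh'|^{1/2}}\right)\prod_{p \le Q}|\sigma_p|+\frac{1}{\log X}.$$
Averaging over $h,h'$ and using $|\sigma_p| \le 1$, we obtain the first bound in the minimum.

If $p \nmid q\Pi$, then $\sigma_p=1-4(1-\Re z_{p,1})/p+O(p^{-2})$. Hence
$$\prod_{p \le Q}|\sigma_p| \lesssim q\exp\Big(-4m'(\chi,t)+8\sum_{p|\Pi}1/p\Big).$$
By H\"older's inequality in the four factors of $\Pi$, the function $\exp(8\sum_{p|\Pi}1/p)$ has bounded mean value. This gives the second bound.

For the third bound, we show that if $p^v$ exactly divides $q$ and $v \ge 1$, then
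\begin{equation}
\label{sigma}
|\sigma_p| \lesssim p^{-v/8}(\Pi,p^v).
\end{equation}
For $v=1$ this is trivial if $p \mid \Pi$, and otherwise it follows from Weil's bound for character sums \cite[Chapter 11]{IK}. Let $v \ge 2$. Then $\chi_p(1+x)=e(bx/p^v)$ whenever $p^{\lceil v/2 \rceil} \mid x$, for some $b$ coprime to $p$. Put $k=\lfloor v/8 \rfloor$ and $w=\lceil v/2 \rceil+k$. The set where $p^{k+1}$ divides one of $n,n+h,n+h',n+h+h'$ has measure at most $4p^{-v/8}$. Outside this set,
$$T_p(n+p^wx)=T_p(n)e(bp^wx\xi'(n)/p^v) \qquad (x \in \Z_p),$$
where the rational function $\xi'$ is evaluated $p$-adically. The average over $x$ vanishes unless $p^{v-w}$ divides $hh'(2n+h+h')$. Since $v-w \ge v/8$, this happens on a set of measure at most $2p^{-v/8}(hh',p^v)$. This proves (\ref{sigma}).

Multiplying over $p \mid q$ we get $\prod_p|\sigma_p| \lesssim q^{-1/9}(\Pi,q)$. The product is also at most $1$, so it is $\lesssim q^{-1/36}(\Pi,q)^{1/4}$. By H\"older's inequality, the mean value of $(\Pi,q)^{1/4}$ is bounded by a constant times the number of divisors of $q$. The third bound follows.
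\end{proof}

We can now finish the proof of Theorem \ref{main}. Hypothesis (\ref{A}) gives $\|g1_{[X,3X]}\|_{[H]} \gtrsim \eta$. Let $\chi_0$, $t_0$ and $\kappa$ be as in Proposition \ref{model}, and let $q$ be the conductor of $\chi_0$. Since $\tau X \le H$, the norm $\|\cdot\|_{[H]}$ is bounded by a constant times $\nU{\cdot}$ at height $X$. Also $(\log H)^{-c} \le \eta^{cC}$. So, if $C$ is large enough,
$$|\kappa| \, \|g_{\chi_0,t_0}1_{[X,3X]}\|_{[H]} \gtrsim \eta.$$
Both factors are $O(1)$, so both are $\gtrsim \eta$. The bound on $\kappa$ gives $m(\chi_0,t_0) \le 2\log(1/\eta)+O(1)$.

We apply Proposition \ref{local} with $L=\min(H/100,X^{11/10}|t_0|^{-1/2})$. Since $|t_0| \le 3T_0$, we have $L \gtrsim \min(H,X^{1/20})$. Therefore $1/L$ and $1/\log X$ are both much smaller than $\eta^4$, and we obtain
$$q \lesssim \eta^{-160}, \qquad m'(\chi_0,t_0) \lesssim \log(1/\eta), \qquad |t_0| \lesssim \eta^{-8}X^2/L^2.$$
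As $\eta^{-8} \le \log X$, the last bound rules out $L=X^{11/10}|t_0|^{-1/2}$. Hence $L=H/100$ and $|t_0| \lesssim \eta^{-8}X^2/H^2$. Adding the bounds for $m$ and $m'$ gives (\ref{pret}), and Theorem \ref{main} follows.

\end{document}
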